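# Generic nonlinear delocalization on a disordered Stark ladder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that cubic nonlinearity destroys dynamical localization on a disordered Stark ladder, at every nonzero field, disorder strength and nonlinearity. For Baire generic realizations and generic localized initial states, the second moment exceeds a power of time along a sequence of times. For generic states decaying faster than every power it is still unbounded. For almost every realization, there are states arbitrarily close to single-site states that spread arbitrarily far.

---

Disorder localizes linear waves on a chain [1], and so does a static field [2]. Simulations without a field indicate that nonlinearity replaces localization by slow spreading [3], which has been attributed to Arnold diffusion [4]. García-Mata and Shepelyansky [5] observed the same effect on a disordered Stark ladder, with $(\Delta n)^2\propto t^\alpha$ and $\alpha\approx0.24$–$0.30$ up to $t=10^8$. At their strongest field they saw no growth and left the outcome open. Spreading was also found numerically on the clean ladder [6].

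The mathematical results go in the opposite direction. Without a field, localization survives for very long times at small hopping and nonlinearity [7,8], and in certain disordered chains the maximum of a packet decays more slowly than any power [9]. With a strong field and weak nonlinearity there are localized quasi-periodic solutions [10]. We know of no earlier proof that even one solution on the nonlinear ladder has a finite but unbounded second moment.

Here we show that such solutions are generic. The model is that of [5]:

$$
i\dot\psi_n=(fn+E_n)\psi_n+\psi_{n+1}+\psi_{n-1}+\beta|\psi_n|^2\psi_n .\tag{1}
$$

The realization $E$ lies in $\mathcal E=[-W/2,W/2]^{\mathbb Z}$, with the product topology. Put $\|\psi\|_p^2=\sum(1+|n|)^p|\psi_n|^2$ and $\|\psi\|=\|\psi\|_0$. Let $\mathcal S_p$ be the set of states with $\|\psi\|=1$ and $\|\psi\|_p<\infty$, with the distance $\|\cdot\|_p$. The space $\mathcal S_\infty=\bigcap_p\mathcal S_p$ carries all these distances. We write $m_2=\sum n^2|\psi_n|^2$ and $(\Delta n)^2=m_2-(\sum n|\psi_n|^2)^2$. A property is *generic* if it holds on a countable intersection of dense open sets.

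Let $H_E$ be the linear operator in (1). For $\beta=0$ the norm $\|H_E\psi\|$ is conserved, and $H_E-fn$ is bounded. So $\Delta n$ stays bounded for every realization and every state in $\mathcal S_2$. Any nonlinearity changes this.

**Theorem.** *Let $f\ne0$, $\beta\ne0$ and $W>0$.*

*(a) For each $p\in[2,\infty)$ there is $\alpha>0$, depending only on $p$, such that for generic $E\in\mathcal E$ a generic $\psi(0)\in\mathcal S_p$ gives*

$$
\limsup_{t\to\infty}\,t^{-\alpha}(\Delta n)^2=\infty .
$$

*(b) For generic $E$, a generic $\psi(0)\in\mathcal S_\infty$ gives $\limsup_{t\to\infty}\Delta n=\infty$.*

*(c) Let the $E_n$ be independent and uniform. Almost surely, for every $p<\infty$ and $\delta>0$, there are a site $y$ and a normalized solution with $\sum(1+|n-y|)^p|\psi_n(0)-\delta_{ny}|^2<\delta$ and $\sup_{t>0}\Delta n>1/\delta$.*

Everything follows from an instability in polynomial time.

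**Proposition.** *For each $p\ge2$ there is $B=B(p)$ with the following property. Let $E^\circ\in\mathcal E$, and let $\psi^\circ$ be normalized and finitely supported. Along a sequence $D\to\infty$ there are $E\in\mathcal E$, equal to $E^\circ$ on $n<D$, and $\psi(0)\in\mathcal S_\infty$, such that $\|\psi(0)-\psi^\circ\|_p\to0$ and $m_2(t)>D$ for some $t\in[0,D^{6pB}]$.*

To deduce the theorem, note that $(E,\psi(0))\mapsto\psi(t)\in\ell^2$ is continuous by Gronwall's inequality. Hence $m_2(t)$ is lower semicontinuous. With $\alpha=1/(12pB)$, the sets

$$
\{(E,\psi(0)):\ m_2(t)>k(1+t)^\alpha\text{ for some }t\ge0\},\qquad k=1,2,\dots,
$$

are open in $\mathcal E\times\mathcal S_p$, and they are dense by the proposition. The moment $m_2$ is bounded on bounded time intervals. The mean position is bounded for all time, by conservation of energy. The Baire and Kuratowski–Ulam theorems now give (a). The same argument with $\alpha=0$ gives (b), since $p$ is arbitrary.

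For (c), fix a state supplied by the proposition for $\psi^\circ=\delta_0$ and large $D$. Its width exceeds $1/\delta$ on a nonempty open set of realizations, which has positive probability. By ergodicity, some translate of almost every realization lies in this set. A translation changes $fn$ only by a constant, so (c) follows.

The idea behind the proposition is to tune the distant potential so that a sparse set of modes is resonant. Most of these modes form a long, almost empty, phase-locked *chain*. Two *relay* modes feed probability and dipole moment into it. Three modes form a *pendulum*, whose full turns shift the phases of the feeding terms. Two *clock* modes let us choose when the turns occur. A suitable timetable then fills the chain.

Several ingredients are borrowed. Selecting resonant modes to obtain growth of norms is the strategy of [11] for the Schrödinger equation on a torus; see [12] for unbounded orbits there. The passage from instability to generic unboundedness follows Hani [13], and normal form barriers appear in [7]. The pendulum mechanism is Arnold's [14], used on lattices with specially chosen couplings in [15]. Our timetable and fixed point argument are related to [16] and [17]. Here the coupling is prescribed by (1), and the construction must tolerate the unknown motion of the original packet $\psi^\circ$.

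We now begin the proof. Reflection and the map $\psi_n\to(-1)^n\bar\psi_n$ allow us to assume $f,\beta>0$. We fix a large integer $B=B(p)$, set $K=\lceil30pB\rceil$, and let an integer $h$ tend to infinity. The scales are

$$
\begin{gathered}
\varepsilon=1/h!,\qquad D=\lceil\varepsilon^{-1/p}\rceil,\qquad N=\varepsilon^{-20},\\
M=\varepsilon^{10},\qquad s_0=\varepsilon^{20p+21},\qquad s_1=\varepsilon^{55}.
\end{gathered}\tag{2}
$$

Constants, including those in $O(\cdot)$, are independent of $h$. The symbol $O^*(x)$ means $O(\varepsilon^{-C_*}x)$, where the exponent $C_*$ depends only on $p$ and not on $B$. We choose $B$ large compared with the finitely many such exponents.

The set $S$ of selected modes consists of the following sites, measured from the site $4D$. Here $a=2h+2$, $R=Bh+10K$ and $R'=Bh+100K^2$.

| Modes | Sites | Probability per mode |
|---|---|---|
| pendulum | $-a,\ 0,\ a$ | about $M$ |
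| clock | $-a-R',\ -a-2R'$ | about $M$ |
| relays | $R,\ R+2h+1$ | about $M$ |
| chain | $2R+2hj,\ \ 0\le j\le N$ | from order $s_0$ to order $s_1$ |

Let $S'=\{n\ge2D\}\setminus S$. To three equally spaced sites we attach the vector with entries $1,-2,1$. We use the following triples:

- $k_0$ on $(-a,0,a)$, and $k_1$ on $(-a-2R',-a-R',-a)$;
- $k_2$ on $(0,R,2R)$, and $k_3$ on $(a,R+2h+1,2R+2h)$;
- $l_1,\dots,l_{N-1}$ on consecutive sites of the chain.

We first need the linear modes. For $E=0$ the eigenvalues are $fn$, and the eigenvectors are the Bessel functions $\mathcal J_{n-x}(2/f)$. For $\sup|E|\le f/4$, perturbation theory gives simple eigenvalues

$$
\lambda_n=fn+(\mathsf a*E)_n+O(\sup|E|^2),\qquad \mathsf a_x=\mathcal J_x(2/f)^2,
$$

with real normalized eigenvectors $e_n$. For $|x-n|$ above a constant, the continued fraction for the decaying solution gives

$$
e_n(x)/e_n(x')=-1/\big(f(x-n)+O(1)\big),\tag{3}
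$$

where $x'$ is the neighbour of $x$ nearer to $n$. The value at the start of each tail is bounded below, since otherwise the three-term recursion would make the whole vector small. Thus, with $k=|x-n|$,

$$
|e_n(x)|\le C^{k+1}/k!\ \text{ for all }k,\qquad |e_n(x)|\ge c^k/k!\ \text{ for large }k.\tag{4}
$$

**Lemma 1.** *Let $\eta=1/(100K)$. For every sufficiently small fixed $w>0$ and all large $h$, there are potentials $\tilde E\in\mathcal E$ of size $O(w)$, continuous in parameters $c_y\in[1-4\eta,1+4\eta]$, $y\in S$, such that*

$$
\big|\lambda_n-fn-w\mathbf 1_{n<2D}-wc_n\mathbf 1_{n\in S}\big|\le2\eta w .\tag{5}
$$

*For each listed triple, with centre $y$ and spacing $k=jh+O(1)$, the coupling $\mu=2\beta\sum_xe_{y-k}(x)e_y(x)^2e_{y+k}(x)$ satisfies $|\mu|=\varepsilon^{2j+o(1)}$, uniformly.*

*Proof.* The Fourier transform of $\mathsf a$ is analytic and equals $1$ at the origin. So the translates of $\mathsf a$ span a dense subspace of $\ell^2$, and $\mathsf a*\mathbf 1_{x<0}-\mathbf 1_{x<0}\in\ell^2$. We can therefore choose a finitely supported $U$, and a finite modification $U^-$ of $\mathbf 1_{x<0}$, with

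$$
\sup|\mathsf a*U-\delta_0|<\eta,\qquad\sup|\mathsf a*U^--\mathbf 1_{x<0}|<\eta .
$$

Set $\tilde E_x=wU^-_{x-2D}+w\sum_{y\in S}c_yU_{x-y}$. Both errors decay faster than exponentially, and the centres are at least $2h$ apart. This proves (5) for small $w$.

Let $Q(E)=\sum_x(-1)^xe_0(x)^2$. We can arrange that $Q(wcU)\ne0$ for all $c\in[1/2,2]$. This is clear if $Q(0)\ne0$. Otherwise the derivative of $Q$ at $0$ in the direction $U$ is $-2\sum U_xe_0(x)\phi(x)$, where $H_0\phi=(-1)^xe_0$ and $\phi\perp e_0$. The vector $\phi$ has infinite support, and $e_0$ has finitely many zeros. So a small change of $U$, made before choosing $w$, makes this derivative nonzero.

Now put $u=e_{y-k}e_{y+k}$. By (3), $u(y+x)/u(y)\to(-1)^x$ as $k\to\infty$. This ratio is at most $C^{|x|}$, by (3) for $|x|\le k/2$ and by (4) otherwise. As $h\to\infty$, the vector $e_y$ approaches the eigenvector for the single impurity at $y$. Dominated convergence gives $\mu=2\beta u(y)[Q(wc_yU)+o(1)]$, and (4) completes the proof. ∎

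Each triple in our list has an endpoint not used earlier in the list. We may therefore choose the signs of the $e_y$ so that all these couplings are positive. Those of $k_0,\dots,k_3$ are called $\mu_0,\dots,\mu_3$.

**Lemma 2.** *On a ball in $\ell^2$ of radius independent of $h$ there is an analytic canonical map $\Phi(z)=\sum z_ne_n+O(\|z\|^3)$ that brings the Hamiltonian of (1), with potential $\tilde E$, to the form*

$$
\sum\lambda_n|z_n|^2+Z(z)+O(\|z\|^{2K+2}).
$$

*The polynomial $Z$ has real coefficients and degrees from $4$ to $2K$. It conserves $\sum|z_n|^2$, $\sum n|z_n|^2$ and $\sum_{S'}|z_n|^2$. Its quartic part consists of the original quartic terms with these conservation laws. A monomial whose indices have diameter $\ell$ has coefficient at most $C^{\ell+1}/\ell!$. The derivatives of $\Phi^{\pm1}$ are uniformly bounded in every weighted $\ell^2$ space whose weight has a $p$-Lipschitz logarithm.*

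*Proof.* Consider a gauge invariant monomial of degree at most $2K$ that violates one of the last two laws. By (5) its frequency is $fj+w(j'+\theta)$, with integers $(j,j')\ne(0,0)$, $|j'|\le K$, and $|\theta|<1/2$. Its modulus is at least $w/2$ if $w(K+1)\le f$. The usual finite sequence of Birkhoff steps removes these monomials. The generators have imaginary coefficients, so $Z$ has real ones.

The quartic coefficients obey the factorial bound by (4). In a Poisson bracket, the diameters $\ell_1,\ell_2$ of the two factors have a sum at least as large as the resulting diameter. This sum is also at least the distance from the contracted index to any remaining index. Since $1/(\ell_1!\ell_2!)\le2^{\ell_1+\ell_2}/(\ell_1+\ell_2)!$, the sum over the contracted index preserves the bound with a larger $C$. Schur's test then bounds the derivatives of the generating vector fields by $C\|z\|^2$ in the stated spaces. ∎

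A coefficient with $\ell\ge jh-O(1)$ is thus at most $\varepsilon^{j-o(1)}$. The same holds for the sum of all such coefficients containing a given index.

We next separate the selected modes from the rest of the wave. Let $E=E^\circ$ on $n<D$ and $E=\tilde E$ on $n\ge D$. For small $z^0$ supported on $S$, take

$$
\psi(0)=c\,\psi^\circ+\mathbf 1_{n\ge D}\Phi(z^0),\tag{6}
$$

with $c>0$ fixed by normalization. This state decays exponentially. Suppose that

$$
m_2(t)\le D\qquad\text{for }0\le t\le\varepsilon^{-6B}.\tag{7}
$$

Then $\tilde\psi=\mathbf 1_{n\ge D}\psi$ has $\|\tilde\psi\|^2\le1/D$. It solves (1) with potential $\tilde E$ and a bounded force on the two sites $D-1$ and $D$.

For $z=\Phi^{-1}(\tilde\psi)$, the weighted bounds show that this force is $O(e^{-D})$ on $n\ge2D$, and that $z(0)=z^0+O(e^{-D})$. Since $Z$ conserves the probability on $S'$, the norm of $z$ on $S'$ stays $O(\varepsilon^{-6B}D^{-K})=O(\varepsilon^{24B})$. Modes with $n<2D$ act on $S$ through coefficients of total size $O(e^{-D})$.

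Remove the phases $e^{-i(fy+w)t}$, which leaves $Z$ invariant, and subtract the initial discrepancy. The modes in $S$ then satisfy

$$
i\dot z_y=\frac{\partial\mathcal H}{\partial\bar z_y}+O(\varepsilon^{24B}),\qquad z(0)=z^0,\qquad
\mathcal H=\sum_{y\in S}d_y|z_y|^2+Z|_S ,\tag{8}
$$

where $d_y=\lambda_y-fy-w$. The error is continuous in $(t,z^0)$. We will use only its size and its continuity.

Write $z_y=\sqrt{I_y}\,e^{-i\varphi_y}$. Every phase $k\cdot\varphi$ occurring in $\mathcal H$ has

$$
k=\sum_{r=0}^3n_rk_r+\sum_jn_j'l_j,\qquad n_r,n_j'\in\mathbb Z .\tag{9}
$$

Indeed, conservation of the dipole moment reads $A_1(h+1)+A_2R+A_3R'+A_4h=0$, with $|A_1|,|A_2|,|A_3|\le4K$. Reducing modulo $h$ gives $A_1+10KA_2+100K^2A_3=0$, so all four coefficients vanish. Subtract multiples of $k_1,k_2,k_3$ and the $l_j$ to clear the outer clock site and the chain. The relations $A_3=A_4=A_2=0$ then clear the other clock site and the relays. What remains is a multiple of $k_0$.

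We split $\mathcal H=H_c+H_l+V$ as follows.

- $H_c$ contains the terms with no chain factor and with $n_1=0$. Its only angle is $k_0\cdot\varphi$.
- $H_l$ contains the terms with a chain factor and no pendulum or clock factor. Its only angles are the $l_j\cdot\varphi$.
- $V$ contains the remaining terms.

The self-interaction of a mode is $b_yI_y^2/2$, with $b_y=\beta\sum_xe_y(x)^4$. Put

$$
\langle u,v\rangle=\sum b_yu_yv_y,\quad \bar b=\langle k_0,k_0\rangle,\quad \sigma_r=\langle k_r,k_0\rangle/\bar b,\quad k_r^\perp=k_r-\sigma_rk_0 .
$$

The $b_y$ agree up to $O(w)$. Hence $(\sigma_1,\sigma_2,\sigma_3)$ is as close as we wish to $(1/6,-1/3,1/6)$. Also put

$$
\gamma=M\sqrt{\bar b\mu_0}=\varepsilon^{12+o(1)},\qquad g=\mu_1/\mu_0=\varepsilon^{2B-4+o(1)},\qquad\omega=1/100 .
$$

We require $d_y=0$ on the chain. On the other seven sites we prescribe the gradient of the angle-independent part of $H_c$ at $I_y\equiv M$: it must be $\gamma\omega$ at the outer clock site and zero elsewhere. These conditions have the form $d_y=d_y^*(c)$, with $d_y^*=O(M)$ continuous in $c$. By (5), the map $c_y\mapsto c_y-(d_y-d_y^*)/w$ sends the cube of parameters to itself. Brouwer's theorem provides a solution, and this fixes $E$.

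Let $I^0$ equal $M$ on the seven sites and $s_0/b_y$ on the chain. By (9), the Hamiltonian motion preserves the affine space

$$
I=I^0+\frac{\gamma}{\bar b}\Big(Pk_0+\sum_{r=1}^3J_rk_r^\perp+\sum_jY_jl_j\Big).
$$

The conjugate angles are $q=k_0\cdot\varphi$, $\theta_r=k_r^\perp\cdot\varphi$ and $\kappa_j=l_j\cdot\varphi$, all lifted to the real line. We measure time in units of $1/\gamma$ and energy in units of $\gamma^2/\bar b$. Up to a constant,

$$
H_c=\tfrac12P^2+\cos q+\omega J_1+\frac1{2\bar b}\sum_{r,r'}\langle k_r^\perp,k_{r'}^\perp\rangle J_rJ_{r'}+O(\varepsilon).\tag{10}
$$

This holds on bounded sets with any fixed number of derivatives. Indeed, interactions between distinct sites have coefficients at most $\varepsilon^{2-o(1)}$, the relative change of the seven actions is $\varepsilon^{2-o(1)}$, and higher degrees cost a factor $M$. From now on $J=(J_2,J_3)$ and $\theta=(\theta_2,\theta_3)$.

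Consider the chain when all its actions are comparable to some $s\in[s_0,2s_1]$. In the original units, $\partial H_l/\partial I_j=b_jI_j+O(\varepsilon s)$. The Hessian in the chain actions is $\operatorname{diag}(b_j)+O(\varepsilon)$, both on $\ell^2$ and on $\ell^\infty$. Terms containing a relay are $O^*(\varepsilon^B)$. The function $H_l$ is even in $\kappa$, and

$$
-\partial_\kappa^2H_l\big|_{\kappa=0}\ge\varepsilon^5s^2 .
$$

This holds because the consecutive triples give a positive diagonal matrix of size $\varepsilon^{4+o(1)}s^2$. All other angle-dependent terms have diameter at least $6h$ or degree at least six, and they contribute at most $\varepsilon^{6-o(1)}s^2$.

The pair $J$ fixes the probability and the dipole moment of the chain. Let $\bar J(s)$ correspond to the profile $I_j=s/b_j$. Then $|\bar J|\le Cs_1N^2/\gamma\le\varepsilon$.

For $J$ near $\bar J(s)$, the function $H_l|_{\kappa=0}$ has a nondegenerate minimum in $Y$, at a point $Y^*(J)$ with $I_j=(s/b_j)(1+O(\varepsilon))$. To see this, let $\mathsf P$ project onto the profiles $(u+vj/N)/b_j$ along the span of the $l_j$. It is a weighted least squares fit by a line, so it is bounded on $\ell^\infty$ uniformly in $N$. The vector $\mathsf PI$ is fixed by $J$. The critical point equation is

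$$
I=\mathsf PI-(1-\mathsf P)(b^{-1}\partial_IH_l-I),
$$

and its right side is a contraction.

Let $h_l(J)$ be the rescaled minimum value. Its gradient is $O(\varepsilon)$. Its Hessian is a Schur complement and lies between $-O(\varepsilon)$ and $O(1)$. We make the canonical change $Y\to Y-Y^*(J)$, $\theta\to\theta+(DY^*)^{\mathsf T}\kappa$, and keep the same letters. Then

$$
H_l=h_l(J)+\tfrac12Y\cdot AY-\tfrac12\kappa\cdot A'\kappa+O^*\big((|Y|+|\kappa|)^3\big).\tag{11}
$$

The matrices $A(J)$ and $A'(J)$ are positive definite. They, their inverses, and all derivatives needed below are $O^*(1)$. For $A^{-1}$ we use that the Gram matrix of the $l_j$ is at least $cN^{-4}$.

It remains to describe $V$. A term without a chain factor has $n_1\ne0$ and diameter at least $2R'$. By (9), it is quartic only if $k=\pm k_1$. These terms sum to $g\cos(\theta_1+\sigma_1q)+O(\varepsilon g)$.

A term with a chain factor has diameter at least $2R-a$, and these terms sum to $O(\varepsilon g)$. If such a term depends on $\theta$, it contains at least $2(|n_2|+|n_3|)$ relay factors. It is then quartic only if $k=\pm k_2$ or $\pm k_3$. These two terms are $(1+O(\varepsilon))\nu_r\cos(k_r\cdot\varphi)$, with

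$$
\nu_r=\frac{\mu_r}{\mu_0}\sqrt{\frac{s}{b_{r-2}M}}=g\,\varepsilon^{o(1)}\sqrt{s/M},\qquad r=2,3,
$$

where $b_0,b_1$ refer to the first two chain sites. All other terms depending on $\theta$ are smaller by a factor $M\varepsilon^{-2-o(1)}$.

We fix the energy at its value on the saddle of (10) with $J_1=0$, $J=0$ and $Y=\kappa=0$, omitting $V$. Let $J_1^*(J)$ be the small value of $J_1$ that keeps the saddle at this energy. Define

$$
\Omega(J)=-\omega\nabla J_1^*(J).
$$

Implicit differentiation gives $\Omega=O(\varepsilon)$ and $c\le D\Omega\le C$. The lower bound comes from the independent relay components of $k_2^\perp$ and $k_3^\perp$ in (10).

Let $G(P,q,J)$ be $H_c$ at $J_1=J_1^*(J)$, minus its saddle value. It is convex in $P$, and even and $2\pi$-periodic in $q$. Hence

$$
G=\tfrac12(\zeta^2-\chi^2),\qquad\zeta=P+O(\varepsilon),\qquad\chi=2(1+O(\varepsilon))|\sin(q/2)|.\tag{12}
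$$

The $O(\varepsilon)$ terms are smooth, and their first two derivatives are also $O(\varepsilon)$.

We work in the region

$$
|G|\le10g,\qquad|J-\bar J(s)|\le\sqrt g\ \text{ for some }s\in[s_0,2s_1],\qquad|Y|+|\kappa|\le2g^{3/4}.\tag{13}
$$

There the energy relation gives $J_1=J_1^*(J)+O(g)$, and $\theta_1$ rotates with speed $\omega+O(\varepsilon)$. We eliminate $J_1$ and use $t=\theta_1/\omega$ as the time. This multiplies the vector field by a scalar $\Lambda=1+O(\varepsilon)$. The equations become

$$
\begin{aligned}
\dot q&=\Lambda\partial_PG+O(\varepsilon g),&\quad\dot P&=-\Lambda\partial_qG+g\sigma_1\sin(\omega t+\sigma_1q)+O(\varepsilon g),\\
\dot\theta&=\Omega(J)+\Lambda\partial_JG+O^*(g),&\dot J_r&=\nu_r\sin(\theta_r+\sigma_rq)+O(\varepsilon\nu_r),\\
\dot\kappa&=\Lambda AY+O^*(g),&\dot Y&=\Lambda A'\kappa+O^*(g).
\end{aligned}\tag{14}
$$

The next lemma fills the chain. It allows an error that depends on the initial point in an arbitrary continuous way, as the error in (8) does.

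**Lemma 3.** *Let $\Xi$ be the compact set of points with $q=-\pi$, $\zeta>0$, $|G|\le4g$, $|J|\le\sqrt g/2$, $|\theta|\le1$ and $|Y|+|\kappa|\le g^{3/4}$. Add to (14) any continuous force $\rho(t,\xi)$, $\xi\in\Xi$, with $|\rho|\le g^3$. Put $s(t)=s_0+(s_1-s_0)g^2t$. For some $\xi\in\Xi$, the solution starting at $\xi$ satisfies*

$$
|G|\le4g,\qquad|J-\bar J(s(t))|\le\sqrt g/2,\qquad|Y|+|\kappa|\le g^{3/4}\qquad(0\le t\le g^{-2}).
$$

*Proof.* We first record a linear estimate. Let $A(t),A'(t)$ be piecewise continuous symmetric matrices between $\Gamma^{-1}$ and $\Gamma$, and let $T\ge1$. The problem

$$
\dot u=Av+f_1,\qquad\dot v=A'u+f_2,\qquad u(0)=u(T)=0
$$

has a unique solution $X=(u,v)$, and

$$
\sup|X|\le C\Gamma^2\sup|(f_1,f_2)|,\tag{15}
$$

with an absolute constant $C$. Indeed, $\frac d{dt}(u\cdot v)\ge\Gamma^{-1}|X|^2-|(f_1,f_2)||X|$. Multiply by $e^{-|t-t_0|/\Gamma}$ and integrate by parts. This gives $\int e^{-|t-t_0|/\Gamma}|X|^2dt\le8\Gamma^3\sup|(f_1,f_2)|^2$. The equation, used on an interval of length $1/\Gamma$, yields (15). Uniqueness follows, and it implies existence.

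*The timetable.* Let $P=\Pi(q,J)$ be the upper separatrix $\zeta=\chi$. Put

$$
\Theta(J)=-\int_{-\pi}^{\pi}\partial_J\Pi\,dq,\qquad\tau=\varepsilon^{-1/2},\qquad\nu=\min(\nu_2,\nu_3)/20 .
$$

Both $\Theta$ and $D\Theta$ are $O(\varepsilon)$. From now on $\bar J$, $\nu_r$ and $\nu$ are evaluated at $s(t)$.

We construct times $\bar t_m$ and phases $\bar\theta(t)$ in cycles of six turns, starting from $\bar t_0=0$ and $\bar\theta(0)=0$. At the start of a cycle, choose six numbers $u_m\in[-1/2,1/2]$ with sum zero such that

$$
\frac16\sum_m(1+u_m)\,\nu_r\,e^{i(\bar\theta_r+2\pi\sigma_rm)}=\nu,\qquad r=2,3.\tag{16}
$$

If $(\sigma_2,\sigma_3)=(-1/3,1/6)$, orthogonality of the characters of $\mathbb Z_6$ gives the solution $u_m=\sum_r(2\nu/\nu_r)\cos(\bar\theta_r+2\pi\sigma_rm)$, with $|u_m|\le1/5$. The five real equations have full rank, so a solution persists for nearby $\sigma_r$.

Choose $\bar t_{m+1}=\bar t_m+\tau(1+u_m)+O(1)$ so that

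$$
\omega\bar t_m+\pi\sigma_1(2m-1)\in2\pi\mathbb Z\qquad(m\ge1).\tag{17}
$$

Let $\dot{\bar\theta}=\Omega(\bar J)$, with $\Theta(\bar J)$ added on each interval $\bar t_m+\tau/4+[0,1]$. We stop at the first end $T$ of a cycle after $g^{-2}$.

*The unknowns.* These are times $t_m$ with $|t_m-\bar t_m|\le\pi/(2\omega)$, the first and last being fixed at $0$ and $T$; numbers $a_m\in[-1,1]$; and a Lipschitz path $(J,\theta,Y,\kappa)$ with

$$
\begin{gathered}
|\theta-\bar\theta|\le\varepsilon^{1/4},\qquad|J-\bar J|\le\varepsilon^{1/4}\sqrt\nu,\qquad|Y|+|\kappa|\le g^{3/4},\\
|\dot\theta|\le\varepsilon^{9/10},\qquad|\dot J|\le g,\qquad|\dot Y|+|\dot\kappa|\le1 .
\end{gathered}\tag{18}
$$

They form a compact convex set in the uniform topology. We define a continuous map of this set to itself, whose fixed points are solutions.

*The pendulum.* On $[t_m,t_{m+1}]$ put $x=q-2\pi m$ and

$$
G_m=G+g\cos(\omega t+\sigma_1q)-g\cos(\omega t+2\pi\sigma_1m).
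$$

Solve the forced equations for $(q,P)$ along the given path, starting from $x=-\pi$, $\zeta>0$, $G_m=a_mg$. For $m=0$ these data and the initial value of the path define $\xi$, and hence the force. If $|x|$ returns to $\pi$, hold $(q,P)$ fixed for the rest of the interval.

Until then, (14) gives $|\dot G_m|\le\omega\sigma_1g|x|+O(\varepsilon g)$. While $|G|\le4g$, formula (12) gives $|\dot q|\ge|x|/2$ wherever $|x|\ge10\sqrt g$. The motion is therefore monotone on the way into the zone $|x|\le10\sqrt g$ and on the way out. It spends a time $O(\log(1/g))$ outside this zone, and $\int|x|\,dt\le4\pi+o(1)$. Thus $G_m$ changes by less than $g/30$, which closes the assumption $|G|\le4g$. The stopping is transversal, so the construction is continuous in the unknowns.

Define

$$
L_m=x(t_{m+1})\,(1+\text{time spent stopped})-\pi .
$$

It vanishes exactly when the pendulum arrives at $x=\pi$ at time $t_{m+1}$. If $a_m\ge1/5$, then $\zeta^2\ge c(x^2+g)$. The passage then takes time $O(\log(1/g))\ll\tau$, so $L_m>0$. If $a_m\le-1/5$, the point $x=0$ is inaccessible, because $G_m=\zeta^2/2\ge0$ there. So $L_m<0$.

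At an interior time $t_m$, let $L_m'$ be the value of $G_m$ on the incoming piece, minus $a_mg$. By (17),

$$
(G_m-G_{m-1})\big|_{t=t_m}=2g\sin(\pi\sigma_1)\sin\omega(t_m-\bar t_m).\tag{19}
$$

Our map sends $a_m$ to $a_m-L_m$ and $t_m$ to $t_m-L_m'$, each projected back onto its allowed interval.

*The chain.* Evaluate the matrices and remainders in the last line of (14), including $\rho$, on the given path and the pendulum pieces. Solve the resulting linear problem with $\kappa(0)=\kappa(T)=0$. By (15), the new $(Y,\kappa)$ and their derivatives are $O^*(g)$. They satisfy (18) because $B$ is large.

*The relays.* Evaluate the forced right sides $\mathsf F_\theta,\mathsf F_J$ of the middle line of (14) in the same way. Put

$$
F_1=\mathsf F_\theta-\dot{\bar\theta}-D\Omega(\bar J)(J-\bar J),\qquad
F_2=\mathsf F_J-\dot{\bar J}-\nu(\theta-\bar\theta).
$$

Then $F_1=O(\varepsilon)$ and $|F_2|\le\varepsilon^{-o(1)}\nu$. On each cycle $[t_{6j},t_{6j+6}]$ write $F_i=\overline{F_i}+d\tilde F_i/dt$, where $\overline{F_i}$ is the mean and $\tilde F_i$ vanishes at both ends.

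Let $F_1^\flat$ and $F_2^\flat$ be the projections of the means onto the balls of radii $\varepsilon^{1/3}\sqrt\nu$ and $\varepsilon^{1/3}\nu$, with $\nu$ taken at the start of the cycle. The new path is $(\bar\theta+\vartheta,\bar J+e)$, where

$$
\dot\vartheta=D\Omega(\bar J)e+F_1^\flat+\frac{d\tilde F_1}{dt},\qquad
\dot e=\nu\vartheta+F_2^\flat+\frac{d\tilde F_2}{dt},\qquad\vartheta(0)=\vartheta(T)=0 .
$$

Use the variables $u=\vartheta-\tilde F_1$ and $v=(e-\tilde F_2)/\sqrt\nu$, with the time $\int\sqrt\nu\,dt$. This is the linear problem above, with $\Gamma=O(1)$ and forces $O(\varepsilon^{1/3})$. There is one extra term, $-\dot\nu v/(2\nu^{3/2})=O^*(g^{3/2})v$, which is absorbed by (15). Hence $\vartheta=O(\varepsilon^{1/3})$ and $e=O(\varepsilon^{1/3}\sqrt\nu)$. The equations then give the derivative bounds in (18).

*The fixed point.* The coefficients and forces in these linear problems depend continuously on the unknowns in $L^1$. Schauder's theorem therefore gives a fixed point.

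The signs of $L_m$ exclude $a_m=\pm1$. So $L_m=0$ and $|a_m|<1/5$ for every $m$. It follows that $L_m'$ differs from (19) by less than $g/2$. Since $2\sin\pi\sigma_1$ is close to $1$, this excludes the endpoints for $t_m$. So $L_m'=0$, and the pendulum pieces join into one solution.

It remains to show that the projections do not change the means. Differentiate the identity $\zeta(\Pi,q,J)=\chi(q,J)$ in $J$ and use (12). This gives

$$
\partial_JG+\partial_J\Pi\,\partial_PG=O\big(|\zeta-\chi|(|\zeta|+\chi)\big)=O(g).
$$

The last step holds because on each piece either $\zeta\ge0$, or both $\zeta$ and $\chi$ are $O(\sqrt g)$. Thus $\Lambda\partial_JG=-\partial_J\Pi\,\dot q+O(g)$, and its integral over a turn is $\Theta(J(t_m))+O^*(g)$. Comparing with the definition of $\bar\theta$, we get

$$
\overline{F_1}=O(\varepsilon\sqrt\nu)+O^*(g)=o(\varepsilon^{1/3}\sqrt\nu).
$$

During a cycle, $\theta$ and $\bar\theta$ change by $O(\varepsilon^{2/5})$. During turn $m$ we have $q=2\pi m+O(\sqrt g)$, except for a time $O(\log(1/g))$. By (16), the mean of the $r$-th component of $\mathsf F_J$ is $\nu\sin\vartheta_r+O(\varepsilon^{2/5-o(1)}\nu)$. Since $|\vartheta|\le\varepsilon^{1/4}$ and $|\dot{\bar J}|\le g^2$, we get $\overline{F_2}=o(\varepsilon^{1/3}\nu)$.

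Both projections are thus inactive. The fixed point solves the forced system (14), and (18) gives the stated bounds. ∎

We can now prove the proposition. Each $\xi\in\Xi$ determines a point $z^0$ continuously: take $\theta_1=0$, find $J_1$ from the energy, and recover $\varphi$ by a fixed linear right inverse. By (2),

$$
\|z^0\|_p^2\le C\big(MD^p+s_0N(Nh)^p\big)\longrightarrow0 .
$$

By Lemma 2, the states (6) tend to $\psi^\circ$ in $\|\cdot\|_p$, uniformly on $\Xi$.

Suppose that (7) holds for all these states. Over that time the error in (8) changes the energy, and the position transverse to the affine space of actions, by $O^*(\varepsilon^{18B})$. So, as long as it stays in (13), each true solution obeys (14) with an additional continuous force of size at most $g^3$.

Multiply this force by a continuous cutoff depending on the past of the solution. Choose the cutoff to equal $1$ until the solution leaves a small neighbourhood of the set described in Lemma 3, and to vanish from before its first exit from (13). This defines $\rho(t,\xi)$ on $[0,T]\times\Xi$. By uniqueness for ordinary differential equations, the solution given by Lemma 3 coincides with the true one.

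The value $s=s_1$ is reached at a physical time at most $2g^{-2}/\gamma\le\varepsilon^{-6B}$. At that time every chain mode has action at least $cs_1$. The weighted bound for $\Phi^{-1}$ gives

$$
1+m_2\ge c\sum_{y\in S}y^2|z_y|^2\ge c\,s_1N^3=c\,\varepsilon^{-5}\gg D ,
$$

which contradicts (7). Hence one of the states (6) has $m_2>D$ at a time at most $\varepsilon^{-6B}\le D^{6pB}$. This proves the proposition and the theorem. ∎

The mechanism respects the selection rule pointed out in [5]: every process conserves the dipole moment. Probability reaches the far end of the chain because the pendulum and relay modes take up the opposite dipole moment. The factorially small couplings of the Stark modes are needed only over distances of order $h$, so they cost only a power of $1/\varepsilon$ in time. This is why the exponent does not depend on $f$, $W$ or $\beta$.

The theorem does not establish the numerical law $\alpha\approx0.3$. Our exponent is small, the growth is proved along a sequence of times, and it is carried by a small part of the total probability. Parts (a) and (b) concern topologically generic realizations, which need not have positive probability. For almost every realization we prove only (c), where the initial state depends on the width to be reached.

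To conclude, nonlinear delocalization on the Stark ladder does occur at arbitrarily late times. Without nonlinearity every state of finite width keeps a bounded width. With any nonlinearity, a generic such state in a generic realization exceeds a power law infinitely often. No field is strong enough to prevent this, including the value $f=2$ at which the simulations of [5] showed no spreading.
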